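# The one- and two-spin facilitated Fredrickson–Andersen models reach equilibrium at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cancrini, Martinelli, Schonmann and Toninelli conjectured that a kinetically constrained model converges to equilibrium after any quench within its ergodic phase. We prove convergence for FA-1f and FA-2f in every dimension, for all equilibrium and initial densities. For FA-1f, convergence is exponential and a single initial vacancy suffices. For FA-2f we obtain a stretched exponential rate. The main tool is a local entropy inequality that holds whatever happens outside a box and has a stretched exponentially small error.

## 1. Introduction

A configuration is a set $\eta\subset\mathbb Z^d$ of *vacancies*. Fix $q\in(0,1)$ and put $p=1-q$. In the FA-$j$f model [FA], each site with at least $j$ vacant neighbours is resampled at rate one and becomes vacant with probability $q$. Let $c_x(\eta)$ indicate that this constraint holds at $x$, and let $\eta^x$ be $\eta$ flipped at $x$. The generator is
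$$\mathcal Lf(\eta)=\sum_x r_x(\eta)\big(f(\eta^x)-f(\eta)\big),\qquad r_x(\eta)=c_x(\eta)\,(q1_{x\notin\eta}+p1_{x\in\eta}).$$
Let $P_t$ be the semigroup and $\mu_\alpha$ the product measure with vacancy density $\alpha$. The measure $\mu=\mu_q$ is reversible, and for $j\le d$ the spectral gap is positive for every $q$ [CMRT1].

The question posed in [CMST, (1.1)] is whether $\mu_{q_0}P_t\to\mu$ when $q_0\ne q$, and whether the convergence is exponential. The dynamics is not monotone, has frozen configurations, and satisfies no uniform logarithmic Sobolev inequality.

**Previous results.**

- [CMST] treats the East model, an oriented model on a tree, and one-dimensional models started near equilibrium.
- For FA-1f with $q>1/2$, Blondel, Cancrini, Martinelli, Roberto and C. Toninelli [BCMRT] proved convergence. Their rate is exponential for $d=1$ and stretched exponential for $d\ge2$.
- For $q$ close to 1, exponential convergence was proved for FA-1f by Mountford and Valle [MV], for supercritical models by Marêché [M], and for general models, including FA-2f, by Hartarsky and F. Toninelli [HT].
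- Results covering the whole ergodic phase have needed special structure. Examples are the linear mixing time of oriented models [C] and convergence for the biased annihilating branching process [MST].

The question for all $q$ was open even for FA-1f on $\mathbb Z$. It is the subject of Conjectures 1 and 2 of Martinelli, Shapira and C. Toninelli [MST], and is recorded as open in [GM].

**New results.** Write $|x|$ for the sup norm, $B(x,r)$ for its balls, and $B_r=B(0,r)$. Let $\|\cdot\|_\Lambda$ be the total variation distance between marginals on $\Lambda$.

**Theorem 1 (FA-1f).** *Let $j=1$, $d\ge1$ and $q\in(0,1)$. There are $c,C>0$ such that, for every $t\ge0$ and every $\eta$ with a vacancy in $B_{ct}$,*
$$\|\delta_\eta P_t-\mu\|_{B_{ct}}\le Ce^{-ct}.$$

For any initial law $\nu$ and local $f$, it follows that
$$|\nu P_tf-\mu(f)|\le C_f\big(e^{-ct}+\nu(\eta\cap B_{ct}=\emptyset)\big).$$
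This proves the conjecture of [CMST] for FA-1f, and both conjectures of [MST], in every dimension.

**Theorem 2 (FA-2f).** *Let $j=2$, $d\ge2$, $q\in(0,1)$ and $q_0\in(0,1]$. There is $c>0$ such that, for every local $f$ and all $t\ge0$,*
$$\int\mu_{q_0}(d\eta)\,|P_tf(\eta)-\mu(f)|\le C_f\,e^{-t^c}.$$

We do not obtain the conjectured exponential rate for FA-2f. We also do not treat $j\ge3$ or the North-East model.

**Method.** Section 3 bounds the entropy entering a box *linearly* by the dissipation near its boundary, up to a very small error. Averaging over nested boxes then absorbs this flux. Consequently an equilibrated region survives for a very long time in any environment (Section 4), and such regions grow (Section 5).

Entropy in nested boxes goes back to Holley and Stroock [HS], and spatially weighted entropy to Fritz [F]. We also use the rectangles process of Aizenman and Lebowitz [AL], canonical paths that carry a mobile group of vacancies (a standard device in this field), and the restricted-chain hypercontractivity of [BCMRT].

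## 2. Equilibrium estimates

### Conventions

Throughout, $j\in\{1,2\}$ and $d\ge j$. Constants $c,C$ may change from line to line and depend on $d$ and the densities. Length scales are taken sufficiently large.

The symbol $\varepsilon_L$ denotes a quantity bounded by $C\exp(-L^c)$, so it absorbs powers of $L$. When a hypothesis contains $\varepsilon_L$, the $\varepsilon_L$ in the conclusion may depend on its constants.

A *run* is a set of consecutive sites on an axis-parallel line. A *layer adjacent to a box* is the set added when one face moves out by one step.

We construct the dynamics from Poisson clocks and coins and use finite speed of propagation:

**(FP)** Suppose two processes use the same clocks and coins, and their initial states and update rules agree within distance $r$ of a finite set $\Delta$. Then they agree on $\Delta$ up to time $cr$, except with probability $C|\Delta|e^{-r}$.

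### Classes

A *bootstrap step* adds to $\eta$ all sites with $c_x(\eta)=1$. For a box $W$, the *closure* $[\eta]_W$ is the result of iterating this step inside $W$, starting from $\eta\cap W$. We say that $\eta$ *spans* $W$ if $[\eta]_W=W$. Let $\pi_W$ be $\mu$ on $W$ conditioned on spanning.

A *class* of $W$ consists of all configurations in $W$ with a given closure. These are the communicating classes of the dynamics in $W$ with no vacancies outside. A *class measure* is $\mu$ conditioned on a class. Let $\Pi_W$ be the $\mu$-conditional expectation given $[\eta]_W$ and $\eta\setminus W$.

For $j=1$ the closure is $\emptyset$ or $W$. For $j=2$, two vacant boxes at $\ell^1$-distance at most 2 fill their *hull*, the smallest box containing both. Repeatedly merging such boxes, starting from single vacancies, gives the following standard facts [AL].

- **(B1)** Every closure is a union of boxes $R$ at mutual $\ell^1$-distance at least 3. The class measure is the product of the $\pi_R$.
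- **(B2)** A spanned box with more than one site is the hull of two smaller spanned boxes at $\ell^1$-distance at most 2. Hence, if it has a side of length at least $s$, it contains a spanned box with longest side in $[s,2s]$.
- **(B3)** A spanned box has *no double gap* in any direction: its first and last cross-sections contain a vacancy, and so does one of any two consecutive cross-sections.

Put $\mathcal D_W(g)=\sum_{x\in W}\mu\big(c_x(\eta\cap W)\operatorname{Var}_xg\big)$, where $\operatorname{Var}_x$ is the variance in the coordinate $x$.

**Lemma 3.** *If all sides of $W$ are at most $n$, where $n\geq 2$, then $\mu\big((g-\Pi_Wg)^2\big)\le n^C\mathcal D_W(g)$.*

For $j=1$ this is known with a constant independent of $n$ [CMRT2, Theorem 6.4]; see also [BCMRT]. The case $j=2$ is proved in Section 7.

Let $\mathsf h(\nu,\nu')=\sum(\sqrt\nu-\sqrt{\nu'})^2$. Its square root is a metric. It decreases under maps, is at most twice the total variation distance, and satisfies $\nu(E)\le2\nu'(E)+2\mathsf h(\nu,\nu')$. If $\nu=f\mu$, Lemma 3 gives
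$$\mathsf h(\nu,\nu\Pi_W)\le2\mu\big((\sqrt f-\Pi_W\sqrt f)^2\big)\le n^C\mathcal D_W(\sqrt f).\tag{1}$$

### The closure is locally determined in equilibrium

Fix $k$, and let $\beta(\eta)$ be the result of $k$ bootstrap steps. Whether $y\in\beta(\eta)$ depends only on $\eta\cap B(y,k)$. To each box $R$ attach an increasing event $A_R$:

- If no side exceeds $k$, then $R$ is *small* and $A_R$ is the event that $R$ is spanned.
- If exactly one side exceeds $k$, then $R$ is a *rod* and $A_R$ is the event of no double gap in that direction.
- Otherwise $R$ is *fat* and $A_R$ is the sure event.

For $j=1$ we only consider boxes with all sides exceeding $k$, and call them fat. Let $\tilde\pi_R$ be $\mu$ on $R$ conditioned on $A_R$.

**Lemma 4.** *Under both $\pi_R$ and $\tilde\pi_R$, we have $R\subset\beta(\eta)$ except with probability $|R|\varepsilon_k$. Moreover, $\|\pi_R-\tilde\pi_R\|_R\le|R|\varepsilon_k$.*

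*Proof.* Since $\{R\subset\beta(\eta)\}\subset\{R\text{ spanned}\}\subset A_R$, it suffices to show $\tilde\pi_R(x\notin\beta(\eta))\le\varepsilon_k$ for each $x\in R$. This is clear for $j=1$.

For $j=2$, let the sides be $a_1\le\dots\le a_d$ and put $m=\lfloor k^{1/(3d)}\rfloor$. If $a_d<m^2$, then $R$ is small and $|R|\le k$, so there is nothing to prove. Otherwise take a sub-box $Q\ni x$ with sides $\min(a_i,m)$ for $i<d$ and $m^2$ for $i=d$. Put $b=\min(a_{d-1},m)$.

The box $Q$ contains $m$ disjoint boxes of length $b$ with the same cross-section as $Q$. Grow each from a corner through boxes with sides $\min(a_i,l)$, for $l=1,\dots,b$. Passing from $l$ to $l+1$ adds at most $d$ layers, each with at least $l$ sites. So each of the $m$ boxes is spanned with probability at least $q\prod_{l\ge1}(1-p^l)^d>0$. One of them is spanned except with probability $e^{-cm}$.

If $b=m$, every cross-section of $Q$ contains a vacancy except with probability $m^2p^m$. If $b<m$, then $Q$ has the cross-section of $R$, and $A_R$ excludes double gaps. In both cases $x$ lies in the closure in $Q$ extended by at most one layer at each end. That box has at most $k$ sites, so $x\in\beta(\eta)$. By Harris' inequality, conditioning on $A_R$ only improves these bounds. ∎

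Let $P^M_t$ be the dynamics in $B_M$ with no vacancies outside.

**Lemma 5.** *For every class measure $\pi$ of $B_M$ and $|g|\le1$, we have $\operatorname{Var}_\pi(P^M_{\sqrt M}\,g)\le\varepsilon_M$.*

*Proof.* Take $k=\lfloor M^a\rfloor$ with $a>0$ small. We show that each box $R$ of the class satisfies
$$\operatorname{Var}_{\pi_R}g\le k^C\sum_{x\in R}\pi_R(c_x\operatorname{Var}_xg)+\varepsilon_M.\tag{2}$$
Tensorization then gives the same inequality for $\pi$. Thus $v(t)=\operatorname{Var}_\pi(P_t^Mg)$ satisfies $v'\le-k^{-C}(v-\varepsilon_M)$, which proves the lemma.

For small $R$, (2) is Lemma 3. Otherwise Lemma 4 lets us estimate the variance under $\tilde\pi_R$. Let $E_Q$ be the $\tilde\pi_R$-expectation given the configuration off $Q$. Then
$$\operatorname{Var}_{\tilde\pi_R}g\le2\sum_Q\tilde\pi_R\big((g-E_Qg)^2\big)+\varepsilon_M.\tag{3}$$
For a fat box, $Q$ ranges over single sites and (3) is tensorization.

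For a rod, $Q$ ranges over the unions $Q_i$ of cross-sections $i,\dots,i+k$. Reveal the cross-sections in order. Each contains a vacancy with conditional probability at least $q$, and on that event the future is independent of the past. Hence the $i$-th martingale increment of $E_{Q_i}g$ is at most $2p^k$ in absolute value. The $i$-th increment of $g$ therefore has $L^2$ norm at most $\|g-E_{Q_i}g\|_2+2p^k$, which gives (3).

Each term in (3) equals $\frac12\mathbb E(g(\eta)-g(\eta'))^2$, where $\eta,\eta'$ have law $\tilde\pi_R$ and agree off $Q$. Except with probability $\varepsilon_M$, both satisfy $R\subset\beta$. Their closures in $W=R\cap(Q+B_k)$ then contain $Q$, and so coincide. The term is therefore at most $2\pi_R((g-\Pi_Wg)^2)+\varepsilon_M$. Lemma 3 now gives (2). ∎

## 3. A local entropy inequality

A *driven chain* on $B_{4L}$ is a single-flip Markov chain with rates $r_x$ for $|x|<4L$. For $|x|=4L$, its rates are arbitrary $[0,1]$-valued functions of the whole configuration.

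Let $\nu_t$ be its law at time $t$. Let $f_n$ be the density, with respect to $\mu$, of the marginal of $\nu_t$ on $B_n$.

**Proposition 6.** *Every driven chain satisfies*
$$\mu(f_L\log f_L)(t)+\int_0^t\mathcal D_{B_L}\big(\sqrt{f_L(s)}\big)\,ds\le K_0+t\varepsilon_L.$$
*Here $K_0=L^C$ for arbitrary $\nu_0$, and $K_0=\varepsilon_L$ for $\nu_0=\mu$.*

The proof uses a modified entropy. We condition on the local closure near the boundary of a box and adjust the reference measure for the restrictions that this closure imposes.

### The modified entropy

Let $100k\le n\le3L$. Put $\Lambda=B_n$ and $\Gamma=\{y:\big||y|-n\big|\le10k\}$. The *observation* of $\eta$ is
$$o(\eta)=(\sigma,\xi),\qquad\sigma=\eta\cap\Lambda,\qquad\xi=\beta(\eta)\cap\Gamma.$$

For $j=2$, attach *clauses* to $\xi$ as follows. Consider boxes $Q\subset\{y:\big||y|-n\big|<10k\}$ with all sides at most $k$.

1. If $Q$ is a connected component of $\xi$, require that $Q$ be spanned.
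2. If $Q$ is a connected component of $\xi\cap\{y:y_i\in\{a,a+1\}\}$ for some $i,a$, require that $Q$ contain a vacancy.

For $j=1$ there are no clauses.

Clauses are increasing events, and every configuration satisfies its own clauses. Indeed, a site of $\beta(\eta)\setminus\eta$ has two neighbours that entered the bootstrap earlier. If the site is in $Q$, both neighbours are in $Q$ in case 1, and at least one is in case 2.

Define
$$Z(o)=\mu(\text{all clauses of }\xi\text{ hold}\mid\eta\cap\Lambda=\sigma),\qquad\rho(o)=\mu_\Lambda(\sigma)Z(o),$$
where $\xi$ is held fixed and $\mu_\Lambda$ is the marginal of $\mu$. Then $q^{|\Gamma|}\le Z(o)\le1$ for every possible observation. Set
$$F(o)=\frac{\nu(\sigma\mid\xi)}{\rho(o)},\qquad H_n(\nu)=\sum_o\nu(o)\log F(o).$$
We have
$$\mu(f_n\log f_n)\le H_n(\nu)\le Cn^d,\qquad H_n(\mu)\le n^C\varepsilon_k.\tag{4}$$
The first two bounds follow from convexity and the bounds on $Z$. For the last, $H_n(\mu)$ is at most the Shannon entropy of $\xi$ plus $\mu(-\log Z)$. Lemma 4 gives $\mu(y\notin\beta)\le\varepsilon_k$, and there are no clauses when $\xi=\Gamma$.

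For $|x|<m$, put $D_x^m=\mu(c_x\operatorname{Var}_x\sqrt{f_m})\le1$. By convexity, $D_x^m$ is nondecreasing in $m$.

We may assume that $\nu_t$ is strictly positive. We only use the identity $\frac d{dt}\nu_t(g)=\nu_t(\mathcal Lg)$ for $g$ determined by $B_{4L-1}$. It also holds for $(1-\theta)\nu_t+\theta\mu$, and we can let $\theta\downarrow0$ after integrating in time.

**Lemma 7.**
$$\frac d{dt}H_n(\nu_t)\le-\sum_{|x|<n-11k}D_x^n+k^C\sum_{||y|-n|\le21k}D_y^{n+30k}+n^d\varepsilon_k.$$

*Proof.* Let $\nu$ be the marginal of $\nu_t$ on $B_{n+30k}$. Conservation of total mass gives $\frac d{dt}H_n=\nu(\mathcal L\log F)=\sum_xT_x$. Here, for a fixed site $x$,
$$T_x=\sum_\eta J(\eta)\lambda(\eta),\qquad J(\eta)=\nu(\eta)r_x(\eta),\qquad\lambda(\eta)=\log\frac{F(o(\eta^x))}{F(o(\eta))}.$$

If $|x|>n+11k$, then $T_x=0$. If $|x|<n-11k$, the flip changes neither $\xi$ nor $Z$. Pair $\sigma$ with $\sigma^x$, use $(a-b)\log(a/b)\ge(\sqrt a-\sqrt b)^2$, and apply convexity to the sum over $\xi$. This gives $T_x\le-D_x^n$.

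Now fix $x$ with $\big||x|-n\big|\le11k$, and put
$$W=B(x,10k),\qquad\gamma=[\eta]_W,\qquad\nu'=\nu\Pi_W,\qquad\delta=\mathsf h(\nu,\nu').$$
By (1), it suffices to prove
$$T_x\le k^C\delta+\varepsilon_k.\tag{5}$$
The measure $\nu'$ satisfies detailed balance at $x$. By Lemma 4,
$$\nu'\big(\beta(\eta)\text{ and }\gamma\text{ differ on }B(x,9k)\big)\le\varepsilon_k.\tag{6}$$

**Step 1: flips that change $\xi$.** A legal flip at $x$ preserves $\gamma$ and can change $\beta$ only in $B(x,k)$. By (6) and detailed balance, the event that it is legal and changes $\xi$ has $\nu'$-probability at most $\varepsilon_k$. Its $\nu$-probability is therefore at most $2\delta+\varepsilon_k$.

Let $o=o(\eta)$ and $o'=(\sigma',\xi')=o(\eta^x)$. Their clauses not contained in $B(x,3k)$ coincide and do not involve $x$. Given $\sigma'$, the other clauses of $\xi'$ hold whenever $B(x,3k)\setminus\Lambda$ is vacant, since $\eta^x$ satisfies them. Hence $\rho(o)\le e^{Ck^d}\rho(o')$.

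Given $\xi$, there are at most $2^{|B_k|}$ choices of $\xi'$, and $\sigma'$ determines $\sigma$. Summing over possible pairs,
$$\sum_\eta Je^\lambda\le\sum_{(o,o')}\nu(\xi)\,\frac{\rho(o)}{\rho(o')}\,\nu(\sigma'\mid\xi')\le e^{C_1k^d}.$$
Use $\lambda\le b+e^{\lambda-b}$ with $b=2C_1k^d$. These flips contribute at most $Ck^d\delta+\varepsilon_k$ to $T_x$.

**Step 2: flips that preserve $\xi$.** These contribute only if $x\in\Lambda$. Call $o=(\sigma,\xi)$ *admissible* if $o=o(\eta)$ for some $\eta$ in which the flip at $x$ is legal and preserves $\xi$. Then $o^x=(\sigma^x,\xi)$ is admissible too. Put $\chi(o)=\rho(o)/\rho(o^x)$.

For $j=2$, let $u,v$ be two vacant neighbours of $x$ in such an $\eta$. A clause box containing $x$ contains both of them in case 1, and at least one in case 2. So no clause depends on $x$ when $u,v$ are vacant. It follows that $Z(o^x)\ge q^2Z(o)$, and that $Z(o^x)=Z(o)$ if $|x|<n$. In particular $\chi\le C$. These conclusions are trivial for $j=1$.

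Pair $\eta$ with $\eta^x$ and write $J^*(\eta)=J(\eta^x)$. For $\lambda>0$,
$$(J-J^*)\lambda\le4\,\big|\sqrt J-\sqrt{J^*}\big|\,\sqrt J\,(e^{\lambda/2}-1).$$
Detailed balance for $\nu'$ gives $\sum(\sqrt J-\sqrt{J^*})^2\le4\delta$. By Cauchy–Schwarz, these flips contribute at most $8\sqrt{\delta\,\Sigma(\nu)}$, where
$$\Sigma(\nu)=\sum_{o\text{ admissible}}\Big(\sqrt{\chi(o)\nu(o^x)}-\sqrt{\nu(o)}\Big)^2.$$

In Step 3 we construct a law $\tilde\nu$ on pairs $(\sigma,\xi)$, within total variation $\varepsilon_k$ of the law of $o$ under $\nu'$, such that
$$\chi(o)\tilde\nu(o^x)=(1+O(\varepsilon_k))\,\tilde\nu(o)\quad\text{for all admissible }o.\tag{7}$$
Since $\chi\le C$, the triangle inequality then gives $\Sigma(\nu)\le C\delta+\varepsilon_k$. This proves (5).

**Step 3: construction of $\tilde\nu$.** Sample $\eta$ from $\nu'$. If $|x|=n$, resample each box $R$ of $\gamma$ independently from $\tilde\pi_R$, keeping the original value of $\gamma$. Put $\sigma=\eta\cap\Lambda$. Let $\xi$ agree with $\gamma$ on $\Gamma\cap B(x,6k)$ and with $\beta(\eta)$ on the rest of $\Gamma$. Lemma 4 and (6) give the total variation bound.

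If $|x|<n$, admissibility implies $c_x(\sigma)=1$ and $Z(o)=Z(o^x)$. Detailed balance then gives (7) exactly.

Suppose $|x|=n$, and fix an admissible $o$, so that $x\in\xi$. If no closure $\gamma$ is compatible with $\xi$, both sides of (7) vanish. Otherwise let $R$ be the box of $\gamma$ containing $x$. Its type, and its intersection with $B(x,6k)$, are determined by $\xi$.

Put $V=B(x,3k)$. Every clause meeting $V$ lies in a single box of $\gamma$. The clauses that meet $V$ and lie in $R$ are equivalent to the conditions of $A_R$ that involve $V$. These are spanning for a small box, the no-double-gap conditions meeting $V$ for a rod, and nothing for a fat box. Let $z(\sigma,\omega)$ be their $\mu$-probability, given $\sigma$ on $\Lambda$ and a configuration $\omega$ off $V\cup\Lambda$.

Decompose $\rho(o)$ according to $\omega$, and $\tilde\nu(o)$ according to $(\gamma,\omega)$. In our construction, $\xi$ does not depend on $\eta\cap V$ once $\gamma$ is given. So both quantities are sums of terms $\mu_\Lambda(\sigma)z(\sigma,\omega)$, with nonnegative coefficients that do not change when $\sigma$ is replaced by $\sigma^x$.

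By symmetry assume $x\in\sigma$, so that $z(\sigma^x,\omega)\le z(\sigma,\omega)$. It remains to show that $z(\sigma^x,\omega)/z(\sigma,\omega)$ is independent of $\omega$, up to a factor $1+O(\varepsilon_k)$, whenever its denominator is positive. For a fat box the ratio is 1. A small box lies inside $V$, so $\omega$ plays no role.

For a rod, number the cross-sections so that $x$ is in section 0. Given $(\sigma^x,\omega)$, the sections contain a vacancy independently, with probabilities $\theta_i\in\{0\}\cup[q,1]$. Put $\theta_i=0$ beyond the ends of the rod. For $|i|\le3k$, $\theta_i$ does not depend on $\omega$.

For $i\ge1$, let $s_i$ be the probability that section $i$ contains a vacancy, given those of our conditions that involve only sections $i,i+1,\dots$. Define $s_{-i}$ symmetrically. Then
$$\frac{z(\sigma^x,\omega)}{z(\sigma,\omega)}=\theta_0+(1-\theta_0)s_1s_{-1},\qquad s_i=\frac{\theta_i}{\theta_i+(1-\theta_i)s_{i+1}}\quad(1\le i\le3k),$$
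with $s_i=0$ when $\theta_i=0$.

If one of $\theta_1,\dots,\theta_{3k}$ vanishes, then $s_1$ is independent of $\omega$. Otherwise $s_{3k}\in[q,1]$, and each map $\log s_{i+1}\mapsto\log s_i$ has Lipschitz constant at most $p$. Thus $\omega$ changes $\log s_1$ by at most $Cp^k$. The same holds for $s_{-1}$, which proves (7). ∎

### Proof of Proposition 6

Take $k=\lfloor L^a\rfloor$ with $a>0$ small. Put
$$w_n=e^{-(n-2L)/\sqrt L},\qquad\mathcal H=\sum_{n=2L}^{3L}w_nH_n,$$
and sum Lemma 7 with these weights.

Consider a site $y$ with $2L-21k\le|y|\le3L-\sqrt L$. Its positive terms total at most $k^Cw_{|y|}D_y^{|y|+51k}$. Its negative terms with $|y|+51k\le n\le|y|+\sqrt L$ have total size at least $c\sqrt L\,w_{|y|}D_y^{|y|+51k}$. For small $a$, the negative terms dominate.

All other positive terms total at most $L^C(e^{-\sqrt L}+\varepsilon_k)=\varepsilon_L$. The negative terms with $n=2L$ and $x\in B_L$ have not been used. By convexity,
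$$\frac d{dt}\mathcal H\le-\mathcal D_{B_L}(\sqrt{f_L})+\varepsilon_L.$$
Integrate and apply (4). ∎

## 4. Local Lyapunov functions

We now convert Proposition 6 into pointwise inequalities for the generator on $\mathbb Z^d$.

**Corollary 8.** *Let $E$ be an event determined by $B_L$.*

*(a) If $\mu(E)\le\varepsilon_L$, there is a function $\Psi$ determined by $B_{4L}$ with*
$$1_E\le\Psi\le1,\qquad\mathcal L\Psi\le\varepsilon_L,\qquad\mu(\Psi)\le\varepsilon_L.$$
*Consequently there is an event $G$ determined by $B_{4L}$, with $\mu(G^c)\le\varepsilon_L$, such that $\mathbb P_\eta(\eta_t\in E)\le(1+t)\varepsilon_L$ for all $\eta\in G$ and $t\geq 0$.*

*(b) If $\pi(E)\le\varepsilon_L$ for every class measure $\pi$ of $B_L$, there is a function $U$ determined by $B_{4L}$ with*
$$0\le U\le L^C,\qquad\mathcal LU\le\varepsilon_L-1_E.$$
*The exponent $C$ depends only on $d$ and $q$.*

*Proof.* Let $\delta=\exp(-L^a)$ with $a>0$ small. Define
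$$U(\sigma)=\max_{\text{driven chains}}\mathbb E_\sigma\int_0^\infty e^{-\delta t}1_E(\eta_t)\,dt.$$
This is a discounted control problem on a finite state space. A single driven chain is optimal for all $\sigma$, and $U$ satisfies Bellman's equation $\delta U=1_E+\max\mathcal L'U$, where the maximum is over the generators $\mathcal L'$ of driven chains [P]. The true boundary rates are among the permitted choices, so $\mathcal LU\le\delta U-1_E$ everywhere.

In case (b), Proposition 6 and (1) give $\int_0^t\nu_s(E)\,ds\le L^C+t\varepsilon_L$. Hence $U\le L^C+\varepsilon_L/\delta$, which suffices for small $a$.

In case (a), start the optimal chain from $\mu$. Proposition 6 and Pinsker's inequality give $\nu_t(E)\le(1+t)\varepsilon_L$. So $\mu(U)\le\varepsilon_L$ for small $a$. On $E$ we have $U\ge1/(1+|B_{4L}|)$, from the time before the first flip.

Take $\Psi=\min\{1,(1+|B_{4L}|)U\}$. Where $\Psi=1$ we have $\mathcal L\Psi\le0$, and elsewhere $\mathcal L\Psi\le\delta$. Finally take $G=\{\Psi\le\sqrt{\mu(\Psi)}\}$. ∎

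Let $j=2$. A *sweep* of $B(x,r)$ is the following event: $B(x,r+1)$ is vacant at time 0, and the only rings in it during $[0,1]$ are one ring at each site of $B(x,r)$, in lexicographic order. These updates are legal, because $y+e_1$ and $y+e_2$ are still vacant when $y$ rings. A sweep therefore leaves a $\mu$-distributed configuration in $B(x,r)$. Under $\mu_\alpha$ it has probability at least $\exp(-Cr^d\log r)$.

The next lemma supplies the vacancies needed for a spanned box to grow in FA-2f.

**Lemma 9.** *Let $j=2$, and suppose the initial law stochastically dominates $\mu_\alpha$ for some $\alpha>0$. For large $m$, every run $I$ of $m$ sites, and $1\le t\le m^{\log m}$,*
$$\mathbb P\big(x\notin[\eta_t]_{B(x,m)}\text{ for all }x\in I\big)\le e^{-\sqrt m}.$$

*Proof.* Put $K=\lfloor(\log m)^{1/(2d)}\rfloor$, $M=\lceil K^{\log K}\rceil$ and $S=\sqrt M$. Then
$$M=m^{o(1)},\qquad\varepsilon_KM^C\to0,\qquad\varepsilon_M\le m^{-2\log m}.$$

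Apply Corollary 8(a) at scale $K$ to $E=\{0\notin[\eta]_{B_K}\}$, using Lemma 4. We obtain $\Psi$ with $g:=\mathcal L\Psi\le\epsilon$, where $0<\epsilon=\varepsilon_K$. This error is too large for the times in the lemma, so we first reduce it to $\varepsilon_M$.

We have $|g|\le CK^d$, and $\pi(g)=0$ for every class measure $\pi$ of $B_M$. By Lemma 5 and Chebyshev's inequality, for a suitable threshold $\varepsilon_M$ the event $E'=\{P_S^Mg>\varepsilon_M\}$ satisfies the hypothesis of Corollary 8(b) at scale $M$. Let $U$ be the resulting function, and put
$$\Phi=\min\{1,\ P_S^M\Psi+\epsilon U\}.$$
This function is determined by $B_{4M}$ and has three properties.

- **$\mathcal L\Phi\le\varepsilon_M$.** By (FP), flipping a boundary site of $B_M$ changes $P_S^M\Psi$ by at most $\varepsilon_M$. Thus $\mathcal LP_S^M\Psi\le P_S^Mg+\varepsilon_M\le\epsilon1_{E'}+\varepsilon_M$. The term $\epsilon\mathcal LU$ cancels $\epsilon1_{E'}$, and truncation at 1 preserves the bound.
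- **$\Phi\le\Psi+1/4$.** Indeed, $P_S^M\Psi\le\Psi+\epsilon S$ and $U\le M^C$.
- **$\Phi=1$ if $0\notin[\eta]_{B_M}$.** In that case the dynamics in $B_M$ never leaves $E$.

Choose sites $x_1,\dots,x_l\in I$ at spacing $10M$, with $l=m^{1-o(1)}$. Put $Y(\eta)=\prod_i\frac12(1+\Phi(\eta-x_i))$. The factors depend on disjoint sets of sites and are at least $1/2$. Hence $\mathcal LY\le m\varepsilon_MY$, and $\mathbb EY(\eta_t)\le2\,\mathbb EY(\eta_1)$.

Some pattern on $B_{4K}$ has $\Psi\le1/4$. A sweep produces it around $x_i$ with probability at least $\exp(-CK^d\log K)=m^{-o(1)}$. These successes dominate independent trials, and each makes its factor at most $3/4$. Therefore $\mathbb EY(\eta_1)\le\exp(-m^{1-o(1)})$. On the event in the lemma, $Y(\eta_t)=1$. ∎

## 5. Growth of equilibrium and proof of Theorem 2

By Lemma 4, Corollary 8(a) applies to $E=\{B_L\text{ is not spanned}\}$. Call the resulting event $G_L$. We say that $\eta$ has an *$L$-seed at $z$* if $\eta-z\in G_L$.

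**Lemma 10.** *There is an integer $\kappa\geq1$, depending only on $d$ and $q$, with the following property. Let the initial law be arbitrary if $j=1$, and dominate $\mu_\alpha$ if $j=2$. Fix $a$, and let $L^2\le N\le L^a$ and $1\le t_0\le L^a$. Let $G$ be determined by $B_{4N}$, with $\mu(G^c)\le\varepsilon_N$.*

*Then, except with probability $\varepsilon_L$, if an $L$-seed appears at a site of $B_N$ by time $t_0$, the process visits $G$ by time $t_0+N^\kappa$.*

*Proof.* Let $\mathcal S$ be the event that such a seed appears, and put $\mathcal A=\{B_{4N}\subset[\eta]_{B_{8N}}\}$. We first show that
$$\mathbb P(\mathcal S,\ \eta_t\notin\mathcal A)\le\varepsilon_L\qquad(t_0\le t\le t_0+N^\kappa).\tag{8}$$
Apply the strong Markov property when the first seed appears, say at $z$. The box $B(z,L)$ is spanned at time $t$ except with probability $\varepsilon_L$. For $j=1$ this implies $\mathcal A$.

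For $j=2$, Lemma 9 shows that every run of $L$ sites in $B_{4N}$ meets $[\eta_t]_{B_{8N}}$, except with probability $\varepsilon_L$. The closure then extends from $B(z,L)$ to $B_{4N}$, one layer at a time. This proves (8).

The event $\mathcal A$ is a union of classes of $B_{8N}$. In each of them, the box containing $B_{4N}$ is fat for $k=N$. By Lemma 4, $\mathcal A\setminus G$ has probability at most $\varepsilon_N$ under every class measure.

Put $T=N^{\kappa-1}$. For large $\kappa$, Corollary 8(b) bounds the expected time spent in $\mathcal A\setminus G$ during a window of length $T$ by $T/4$, from any starting point. Divide $[t_0,t_0+N^\kappa]$ into $N$ such windows. Except with probability $2^{-N}$, at least half of some window is spent outside $\mathcal A\setminus G$.

If $G$ is not visited, that time is spent outside $\mathcal A$. By (8) and Markov's inequality, this happens together with $\mathcal S$ with probability at most $2N\varepsilon_L$. ∎

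For the rest of this section, start FA-2f from $\mu_{q_0}$, and start FA-1f from any $\eta\ni0$.

**Seeds of every size appear with positive probability.** Fix a large $L_0$ and put $L_{i+1}=L_i^2$. Apply Lemma 10 with $L=L_i$, $N=L_{i+1}$, $t_0=2L_i^\kappa$ and $G=G_N$, and sum the errors. Except with probability $\varepsilon_{L_0}$, an initial $L_0$-seed at 0 leads, for every $i$, to an $L_i$-seed at 0 by time $2L_i^\kappa$. We apply this from time 1.

For $j=1$, fix a nonempty pattern in $G_{L_0}$. A bounded sequence of legal flips in $B_{4L_0}$ produces it from any $\eta\ni0$. So it is present at time 1 with probability bounded below uniformly in $\eta$.

For $j=2$, condition on a sweep of $B_{4L_0}$. At time 1 a seed is present except with probability $\varepsilon_{L_0}$. The conditional law dominates $\mu_\alpha$ with $\alpha=\min(q,q_0/e)$, because an initial vacancy whose clock has not rung is still vacant. This $\alpha$ does not depend on $L_0$.

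In both cases there is $\theta>0$ such that, for all $i$,
$$\mathbb P(\text{an }L_i\text{-seed appears at }0\text{ by time }3L_i^\kappa)\ge\theta.\tag{9}$$

**Some seed appears with high probability.** Put $L=L_i$, $N=L^{\kappa+2}$ and $t_0=3L^{\kappa+1}$.

For $j=2$, apply (9) at the $L$ sites $lL^{\kappa+1}e_1$, $1\le l\le L$. By (FP), these trials can be coupled to independent ones with error $\varepsilon_L$.

For $j=1$, tag the initial vacancy. Whenever the tagged site has a legal ring, move the tag to a vacant neighbour. The tag stays on a vacancy and jumps at rate at most 1. Apply (9) in $L$ successive time windows, each centred at the current tag.

In both cases an $L$-seed appears in $B_N$ by time $t_0$, except with probability $\varepsilon_L$.

**Conclusion.** Let $|f|\le1$ be determined by $B_{N/2}$. Put $S=\sqrt N$ and $\psi=|P_S^Nf-\mu(f)|$. Lemmas 4 and 5 give $\mu(\psi)\le\varepsilon_N$. Apply Corollary 8(a) to $E=\{\psi>\sqrt{\mu(\psi)}\}$, and let $G$ be the resulting event.

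By Lemma 10, $G$ is visited by time $t_0+N^\kappa$, except with probability $\varepsilon_L$. Given a large $t$, choose $i$ with $t^b\le L_i\le t^{2b}$. Here $b>0$ is fixed and so small that $t_0+N^\kappa\le t-S$. The strong Markov property gives $\mathbb E\psi(\eta_{t-S})\le\varepsilon_t$. By (FP) and Jensen's inequality,
$$\mathbb E\,|P_tf(\eta_0)-\mu(f)|\le\mathbb E\,|P_Sf(\eta_{t-S})-\mu(f)|\le\varepsilon_t.$$
This proves Theorem 2. ∎

The bounds are uniform in $f$. For FA-1f we have therefore shown
$$\sup_{\eta\ni0}\|\delta_\eta P_t-\mu\|_{B_{t^c}}\le\varepsilon_t.\tag{10}$$

## 6. Proof of Theorem 1

**Vacancies spread at linear speed.** Let $X_y(\eta)$ be the distance from $y$ to the nearest vacancy. Fix a large $T$ and put $\lambda=1/T$.

Apply (10) around a vacancy nearest to $y$. It gives $X_y(\eta_T)\le\max\{X_y(\eta)-1,2T\}$, except with probability $\varepsilon_T$. Tagging that vacancy shows that the increase of $X_y$ during time $s$ is dominated by a Poisson variable of mean $s$. By Cauchy–Schwarz,
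$$P_Te^{\lambda X_y}\le(e^{-1/T}+\varepsilon_T)e^{\lambda X_y}+e^2.$$
The coefficient is less than 1 for large $T$. Iterating,
$$P_te^{\lambda X_y}\le Ce^{-ct}e^{\lambda X_y}+C.\tag{11}$$
By (FP), the same proof works on all sufficiently large tori, with uniform constants.

**Many time windows are good.** View $B_n$ as a torus. Let $u=c_1n$, with $c_1$ so small that (FP) couples the torus and lattice processes on $B_{n/2}$ up to time $u$, with error $e^{-cn}$.

Take $k=\lfloor n^a\rfloor$ with $a>0$ small, and partition the torus into boxes with sides between $20k$ and $40k$. Let $\mathcal G$ be the event that every box contains a vacancy. Call a time window of length $k$ *good* if the process stays in $\mathcal G$ throughout it, and *bad* otherwise.

Put $Y=\sum_ye^{\lambda X_y}\ge1$. For some $b>0$,
$$\mathbb E_\eta\big[e^{bk1_{\rm bad}}Y(\eta_k)\big]\le Cn^dY(\eta).\tag{12}$$
To see this, suppose first that $\max_yX_y>k$. Then $Y\ge e^{\lambda k}$, and (11) gives $P_kY\le e^{-bk}Y$.

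Otherwise, tag a vacancy near the centre of each box. A bad window requires some tag to make at least $8k$ jumps, so $\mathbb P({\rm bad})\le Cn^de^{-k}$. Since $\lambda$ is small, Cauchy–Schwarz and the Poisson bound give $\mathbb E_\eta[1_{\rm bad}Y(\eta_k)]\le e^{-k/4}Y(\eta)$. Together with (11), this proves (12).

Iterate (12) over $m=\lfloor u/(2k)\rfloor$ windows. At least half are bad with probability at most $Y(\eta)e^{-bu/4+o(n)}$. This is at most $e^{-cn}$ if
$$\max_yX_y(\eta)\le c_2n,\tag{13}$$
where $c_2>0$ is sufficiently small.

**Good windows regularize the density.** Consider the chain in which flips leaving $\mathcal G$ are suppressed. Its reversible measure $\mu(\cdot\mid\mathcal G)$ is a product over the boxes. In each box, the logarithmic Sobolev constant is at most $C\log(1/\pi_{\min})$ times the Poincaré constant [DS]. By Lemma 3 and tensorization, the restricted chain has logarithmic Sobolev constant at most $k^C$.

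By Gross's theorem [G], its time-$k$ operator is a contraction from $L^r$ to $L^{r'}$, for $r>1$ and $r'-1=(r-1)e^{k^{-C}}$. The original chain killed on leaving $\mathcal G$ is dominated by the restricted chain, and $\mu(\mathcal G)\ge1/2$.

By reversibility, evolving a density through a good window therefore has norm at most 2 from $L^r(\mu)$ to $L^{r'}(\mu)$. Evolving through a bad window is dominated by $P_k$, so it contracts every $L^r(\mu)$.

The density of $\delta_\eta$ has $L^r$ norm at most $C$ for $r=1+1/|B_n|$. If $a$ is small, $m/2$ good windows raise this exponent above 2. Sum over the at most $2^m$ sequences of good and bad windows. Under (13), the law at time $mk$ is the sum of a measure of mass at most $e^{-cn}$ and a measure whose density has $L^2$ norm at most $C4^m=e^{o(n)}$.

Let $|f|\le1$ be determined by $B_{n/2}$. The positive spectral gap on $\mathbb Z^d$ [CMRT1] and (FP) give $\|P_{u-mk}f-\mu(f)\|_2\le e^{-cn}$ on the torus. By Cauchy–Schwarz, every torus configuration satisfying (13) has
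$$|P_uf(\eta)-\mu(f)|\le Ce^{-cn}.\tag{14}$$

**Return to $\mathbb Z^d$.** Take $n=\lfloor c_3t\rfloor$ with $c_3$ small, and suppose $\eta$ has a vacancy in $B_n$. By (11), $\mathbb Ee^{\lambda X_y(\eta_{t-u})}\le C$ for all $y\in B_n$. So $\eta_{t-u}\cap B_n$ satisfies (13), except with probability $Ce^{-cn}$. Now (FP) and (14) give $\|\delta_\eta P_t-\mu\|_{B_{n/2}}\le Ce^{-cn}$. ∎

## 7. Proof of Lemma 3 for FA-2f

Let $\mathcal C(n)$ be the best constant in Lemma 3. It is finite because each class is irreducible. By (B1) and tensorization, it is the largest Poincaré constant of $\pi_R$ over boxes $R$ with sides at most $n$.

Put $s=\lceil C_1\log n\rceil$ with $C_1$ large. We prove
$$\mathcal C(n)\le n^C\,\mathcal C(10s).\tag{15}$$
Induction then gives $\mathcal C(n)\le C'n^{2C}$, as required.

### Moves and reachable sites

Fix $R$. A *segment* is a run of $s$ sites. A box is *dense* for $\zeta$ if every segment in it meets $\zeta$. An *$r$-set* is a subset of $R$ covered by $r$ segments. For fixed $r$ there are at most $n^C$ such sets, and changing a configuration on one changes its $\mu$-weight by a factor at most $n^C$.

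A *move* changes a configuration inside a box $Q\subset R$ with sides at most $10s$, while preserving its closure in $Q$. Legal flips are moves. Moves can be reversed, and they remain moves when the same vacancies are added at both ends.

A site $y$ is *$r$-reachable* from $\zeta$ if moves lead from $\zeta$ to $\zeta\cup\{y\}$ through configurations of the form $\zeta\cup(r\text{-set})$. After erasing loops, such a path has length at most $n^C$. Auxiliary vacancies can always be removed by reversing their creation while keeping $y$ vacant.

**(R1)** *If $\zeta$ spans a box $Q\subset R$ and meets every run of $2s$ sites in $Q$, then all sites of $Q$ are $r_0$-reachable, where $r_0=r_0(d)$.*

If all sides $a_i$ of $Q$ are at most $10s$, one move suffices. Otherwise call a sub-box with sides $\min(a_i,2s)$ a *tile*. Its *frame* is the union of its $d$ edges at its lowest corner. The frame spans the tile.

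By (B2), $Q$ contains a spanned box with longest side in $[2s,4s]$. Extend it in the other directions until it contains a tile. Each new layer contains a run of $2s$ sites, so the box remains spanned. Thus one move adds the frame of a tile.

One move also replaces the frame of a tile by that of a tile shifted by one step. Indeed, the new layer either contains a run of $2s$ sites, or is a full cross-section of $Q$, in which case (B3) applies. So each tile generates the other, using at most one additional layer. Carry the frame to a tile containing $y$, add $y$, and reverse the earlier moves. This proves (R1).

**(R2)** *If all sites of a box and one site of an adjacent layer in $R$ are $r$-reachable, then all sites of that layer are $(r+4)$-reachable.*

Walk an added vacancy through the layer. To pass from $v$ to a neighbour $v'$, first add their two neighbours in the box. Then add $v'$ and remove $v$ by legal flips, and remove the two auxiliary vacancies. Sites of $\zeta$ are never removed.

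**(R3)** *There is $r_1=r_1(d)$ with the following property. If $\zeta$ spans $R$ and $R$ is not dense, then some segment in $R$ misses $\zeta$ and consists of $r_1$-reachable sites.*

Suppose not. Then any box of $r_1$-reachable sites is dense. We prove by induction on volume that every spanned box $Q\subset R$ is dense, which is a contradiction for $Q=R$. Below, reachability is derived from (R1) in a bounded number of operations, so one value of $r_1$ suffices.

If all sides of $Q$ are at most $10s$, every site is reachable in one move. Otherwise write $Q$ as the hull of $Q_1,Q_2$, as in (B2). Both are dense by induction, so their sites are reachable by (R1). We may assume that $Q_1$ has length at least $s$ in direction 1.

Let $\zeta'$ be $\zeta$ together with a shortest lattice path from $Q_1$ to $Q_2$. This path has at most three sites, and we reach $\zeta'$ by adding its endpoints and then its midpoint. Hence sites reachable from $\zeta'$ are reachable from $\zeta$.

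Choose a maximal box $Q'$ with $Q_1\subset Q'\subset Q$ that is dense for $\zeta$ and spanned by $\zeta'$. By (R1) and (R2), adding an adjacent layer that contains a reachable site preserves density. By maximality, no adjacent layer inside $Q$ meets $\zeta'$. Thus $Q'$ contains the added path and meets $Q_2$.

Every adjacent layer inside $Q$ therefore meets $Q_2$, so adding it preserves density. Since the layer has no vacancy, it contains no segment, and so it is orthogonal to direction 1. Hence $Q'$ has the full cross-section of $Q$.

If $Q'\ne Q$, then by (B3) the layer after an adjacent one contains a vacancy. The site between this vacancy and $Q'$ is reachable. By (R2) applied twice, adding both layers gives a dense box, which is also spanned by $\zeta'$. This contradicts maximality. So $Q=Q'$ is dense, and (R3) follows.

### Paths between spanning configurations

In this subsection $\mu$ denotes its marginal on $R$, and $\mathcal S$ is the event that $R$ is spanned.

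**Making a configuration dense.** Let $\eta\sim\pi_R$. Independently, let $\omega$ have law $\mu$ conditioned on $R$ being dense, an event of probability at least $1/2$.

Starting from $\eta$, repeatedly choose a segment $I$ given by (R3), and add the sites of $\omega\cap I$ one at a time. After at most $n^d$ rounds we reach a dense spanning configuration $\hat\eta$.

Between rounds, the state is $\zeta=\eta\cup(\omega\cap X)$, where $X$ is a union of segments disjoint from $\eta$. Thus $\zeta$ and $X$ determine both $\eta$ and $\omega\cap X$. The probability that a given $\zeta$ occurs in this way is at most $2\pi_R(\zeta)\sum_Xp^{|X|}$.

A minimal representation of $X$ as a union of $l$ segments covers each site at most $2d$ times. Therefore
$$\sum_Xp^{|X|}\le\sum_{l\ge0}\big(dn^dp^{s/(2d)}\big)^l\le2.$$
In particular, the law of $\hat\eta$ is at most $4\pi_R$. All other states on the path differ from such a $\zeta$ by an $O(1)$-set. So the path visits any given configuration $\tau$ with probability at most $n^C\pi_R(\tau)$.

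**Joining two dense configurations.** Let $\hat\eta,\hat\eta'$ be independent outputs of this procedure. Enumerate $R$ lexicographically as $y_1,y_2,\dots$, with the longest direction most significant. Let $\zeta_i$ agree with $\hat\eta'$ on $y_1,\dots,y_i$ and with $\hat\eta$ elsewhere. Let $F_i$ be the frame of a tile of $R$ containing $y_i$.

The configuration $(\zeta_i\setminus\{y_i\})\cup F_i$ meets every run of $2s$ sites, because such a run contains a segment lying entirely before or entirely after $y_i$.

It also spans $R$. If two sides of $R$ are at least $2s$, the tile grows layer by layer. Otherwise the tile contains the whole cross-section through $y_i$, and (B3) applies on each side of that cross-section.

By (R1), we can therefore follow
$$\hat\eta\to\zeta_0\cup F_1\to\zeta_1\cup F_1\to\zeta_1\cup F_1\cup F_2\to\zeta_1\cup F_2\to\cdots\to\hat\eta',$$
changing one site at a time. Every state on the resulting path of moves differs from some $\zeta_i$ by an $O(1)$-set.

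Let $\zeta_i^*$ be defined with $\hat\eta$ and $\hat\eta'$ exchanged. The pair $(\zeta_i,\zeta_i^*)$ determines $(\hat\eta,\hat\eta')$ and has the same product weight. Also $\zeta_i^*\cup F_i$ spans $R$, so the possible values of $\zeta_i^*$ have total weight at most $q^{-|F_i|}\mu(\mathcal S)$. Hence
$$\mathbb P(\zeta_i=\tau)\le16\,q^{-|F_i|}\,\frac{\mu(\tau)}{\mu(\mathcal S)}\le n^C\frac{\mu(\tau)}{\mu(\mathcal S)}.$$

**Conclusion.** We have joined two independent samples of $\pi_R$ by at most $n^C$ moves, visiting each $\tau$ with probability at most $n^C\pi_R(\tau)$. A move in $Q$ leaves $\Pi_Qg$ unchanged. Cauchy–Schwarz along the path gives
$$\operatorname{Var}_{\pi_R}g\le n^C\sum_Q\pi_R\big((g-\Pi_Qg)^2\big)\le n^C\,\mathcal C(10s)\sum_{x\in R}\pi_R(c_x\operatorname{Var}_xg),$$
where $Q$ ranges over the sub-boxes of $R$ with sides at most $10s$. This proves (15). ∎
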